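# Chinburg's second conjecture and families of $(\varphi,\Gamma)$-modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L/K$ be a finite Galois extension of $p$-adic fields, with no restriction on $p$ or on the ramification. We first construct a volume form on the cohomology of $(\varphi,\Gamma)$-modules over the Robba ring which is analytic in families and integral over group rings. We then compare it with the volume form defined by the $p$-adic logarithm, and find that the ratio is given by Galois Gauss sums. This proves Breuning's equivariant local epsilon constant conjecture for $L/K$. It follows that the epsilon constant conjecture of Bley and Burns, and Chinburg's conjecture $\Omega(N/F,2)=W_{N/F}$, hold for every Galois extension of number fields.

**Contents.** 1. Introduction. 2. A volume form on cohomology. 3. On Gauss sums. 4. On integrality. 5. Comparing epsilon constants and Euler characteristics.

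## 1. Introduction

This paper concerns the relation between the additive Galois module structure of number fields and the constants in the functional equations of Artin $L$-functions. We prove the conjectured relation for arbitrary ramification. The central step adapts the method by which Le, Strauch and Wang [LSW] determine the functions on the moduli stack of $(\varphi,\Gamma)$-modules.

### 1.1. Tame extensions, root numbers, and Galois Gauss sums

We begin with the classical case. Let $N/F$ be a Galois extension of number fields with group $G$. The root numbers of the symplectic characters of $G$ define a class $W_{N/F}$ in the locally free class group $\mathrm{Cl}(\mathbb Z[G])$. If $N/F$ is tame, then $\mathcal O_N$ is locally free over $\mathbb Z[G]$, and Taylor [Ta] proved Fröhlich's conjecture that its class is $W_{N/F}$.

The heart of that theorem is local. The quotient of a norm resolvent by a Galois Gauss sum, as a function on the characters of $G$, is essentially the determinant of a unit in a $p$-adic group ring; see [Fr].

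### 1.2. Wild extensions, epsilon constants, and families of $(\varphi,\Gamma)$-modules

Now allow arbitrary ramification. Using the local fundamental classes, Chinburg [Ch] defined a class $\Omega(N/F,2)\in\mathrm{Cl}(\mathbb Z[G])$, equal to the class of $\mathcal O_N$ in the tame case. His *second conjecture* asserts that $\Omega(N/F,2)=W_{N/F}$. It is known modulo the kernel group [Ho], for absolutely abelian fields of odd conductor [Gr], and for quaternion fields over $\mathbb Q$ [HST], among other cases.

Bley and Burns [BB] refined it to an equality in $K_0(\mathbb Z[G],\mathbb R)$. Breuning [Br] isolated the local content of the refinement. To a Galois extension $L/K$ of $p$-adic fields with group $G$ he attached an element
$$R_{L/K}\in K_0(\mathbb Z_p[G],\mathbb Q_p),$$
recalled in 5.1.1, and conjectured that it vanishes. He proved this for tame extensions, and for abelian extensions of $\mathbb Q_p$ with $p$ odd. Further cases are extensions of small degree [BD] and certain weakly ramified abelian extensions [BC]. To our knowledge the conjecture was open even for cyclic extensions of a general $p$-adic field.

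*Result on local epsilon constants.*

**Theorem 1.2.1** (Theorem 5.1.2). *For every prime $p$ and every finite Galois extension $L/K$ of finite extensions of $\mathbb Q_p$, one has $R_{L/K}=0$.*

*Result on Galois module structure.*

**Theorem 1.2.2** (Corollary 5.1.3). *The conjecture of Bley and Burns holds for every Galois extension $N/F$ of number fields. In particular $\Omega(N/F,2)=W_{N/F}$.*

*The method.* In [LSW, §5], a function on the stack is restricted to a space of characters. Companion points give relations between its values at integral weights, in which the unramified parameters are multiplied by powers of a uniformizer. One then takes weights which converge $p$-adically while tending to infinity in $\mathbb R$. This forces Laurent coefficients to vanish, and the density of integral weights in every component of weight space spreads the conclusion.

We use this mechanism to evaluate an Euler characteristic, in three steps. Firstly, in sec. 2, we construct a volume form $\xi_D$ on the cohomology of any $(\varphi,\Gamma)$-module $D$, étale or not. Secondly, in sec. 3, we consider modules induced from a character of $K^\times$. The ratio of the de Rham volume form to $\xi_D$, divided by a Gauss sum, satisfies a relation of the above kind, and the approximation argument shows that it is constant. Wild characters are reached because they lie on the same connected curves as crystalline ones. Finally, in sec. 4, we show that on Artin representations $\xi$ is the determinant of a unit of a group ring.

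*Connection with earlier work.* The form $\xi_D$ is in the spirit of the $\varepsilon$-isomorphisms of Kato, Fukaya–Kato [FK] and Nakamura [Na]. The bases $(1+T)\varphi^n(e)$ used to define it come from [Co] and [KPX, §3.1]. The behaviour of $\varepsilon$-isomorphisms under change of weights is studied in [IN]. Interpolation of Gauss sums along Lubin–Tate character varieties appears in [MSVW], for analytic cohomology.

## 2. A volume form on cohomology

### 2.1. Preliminaries

**2.1.1.** *Notation.* Fix $\overline{\mathbb Q}_p\subset\mathbb C_p$, with $v(p)=1$, and a generator $\zeta=(\zeta_{p^n})$ of $\mathbb Z_p(1)$. The coefficient field $E\subset\overline{\mathbb Q}_p$ is finite over $\mathbb Q_p$ and is enlarged when necessary. The cyclotomic character $\varepsilon$ has weight $1$. Reciprocity maps send uniformizers to geometric Frobenius elements, and $\mathrm{unr}(\alpha)$ is the unramified character sending uniformizers to $\alpha$.

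Let $X=\mathrm{Sp}(A)$ be a reduced affinoid over $E$, and let $\mathcal R_A$ be the Robba ring for $\mathbb Q_p$, with variable $T$ and $t=\log(1+T)$. A $(\varphi,\Gamma)$-module $D$ over $\mathcal R_A$ is defined on some annulus $0<v(T)\le r$ with $r<1$. For a closed interval $I\subset(0,r]$ with rational endpoints, $D^I$ denotes its sections over $v(T)\in I$.

By [KPX, 6.2.14], $\det D=\mathcal R_A\otimes_A\ell(D)$ for a canonical invertible $A$-module $\ell(D)$ on which $\varphi$ and $\Gamma$ act by scalars. Let $\lambda\in A^\times$ be the eigenvalue of $\varphi$.

**2.1.2.** *Cohomology over weight space.* Put $n_0=1$ if $p$ is odd and $n_0=2$ if $p=2$. For $n\ge n_0$ let $\gamma_n\in\Gamma$ satisfy $\varepsilon(\gamma_n)=\exp(p^n)$, and let $\Gamma_n$ be the closed subgroup it generates. Let $\Delta$ be the torsion subgroup of $\Gamma$, and put $\gamma=\gamma_{n_0}$. The characters $\kappa$ of $\Gamma/\Delta$ form an open disc $\mathcal W$, with functions
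$$y=\kappa(\gamma)-1,\qquad Y_n=\kappa(\gamma_n)-1,\qquad \mathrm{wt}=p^{-n}\log(1+Y_n).$$
Let $\mathcal A_n^I\subset\mathcal W$ be the annulus $v(Y_n)\in I$, that is, $v(y)\in p^{n_0-n}I$.

We use the following results of [KPX, §§3.3, 4.4].

- The cohomology of $D\otimes\kappa^{-1}$ is a perfect complex $\mathcal C$ on $X\times\mathcal W$. It commutes with base change and satisfies Tate duality and the Euler characteristic formula.
- Its global sections are computed by $[D\xrightarrow{\psi-1}D]_\Delta$, in degrees $1$ and $2$. For Galois representations this extends Fontaine's description of Iwasawa cohomology [CC].
- The $A$-module $D/(\psi-1)$ is finite.

Apply the last statement to $D$ and to its Tate dual $D^*$. It shows that where $v(y)$ is small, uniformly on $X$, the complex $\mathcal C$ is a vector bundle $\mathcal H$ in degree $1$, of the same rank as $D$. Put $\mathcal L=(\det\mathcal C)^{-1}$.

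**2.1.3.** *Constant terms.* Let $X$ be connected, and let $h$ be a unit on the product of $X$ with a closed annulus, possibly a circle, with coordinate $y$. At each Berkovich point of $X$, one Laurent term of $h$ strictly dominates the others, and its index is locally constant. Thus $h=ay^j(1+h_1)$ with $a\in A^\times$ and $|h_1|<1$. Successive approximation gives a unique factorization
$$h=c(h)\,y^j\,h^+h^-,\qquad c(h)\in A^\times,$$
where $h^+$ extends to a unit on the disc around $0$, $h^-$ extends to a unit on the disc around $\infty$, and $h^+(0)=h^-(\infty)=1$.

The map $c$ is multiplicative, commutes with base change, and is unchanged by shrinking the annulus. If $|h-1|<1$, then $|c(h)-1|\le|h-1|$. If $h$ is a unit on the disc, then $c(h)=h(0)$. Substituting $Y_n$ into each factor shows that $c(a(Y_n))=c(a)$ for a unit $a$ on $v(T)\in I$.

**2.1.4.** *Local freeness.* A vector bundle on the product of $X$ with a closed annulus or disc becomes free over a finite affinoid covering of $X$. Indeed, over a Berkovich point of $X$ the ring of functions is a principal ideal domain. A basis there can be approximated by sections over a neighbourhood, and by compactness these form a basis over a smaller neighbourhood.

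### 2.2. The construction

**Lemma 2.2.1.** *Let $e$ be a basis of $D^I$. For $n\gg0$, the action of $\Gamma$ on $(D^{I/p^n})^{\psi=0}_\Delta$ extends by continuity to $\mathcal O(X\times\mathcal A^I_n)$, and this module is free with basis $e^{(n)}=(1+T)\varphi^n(e)$. If $e'=eM(T)$ is another basis, then $e'^{(n)}=e^{(n)}M_n(Y_n)$ with $M_n\to M$.*

*Proof.* We have
$$(D^{I/p^n})^{\psi=0}=\bigoplus_{\sigma\in\Gamma/\Gamma_n}\sigma\big((1+T)\varphi^n(D^I)\big).$$
On the summand $\sigma=1$, identified with $D^I$, the element $\gamma_n-1$ acts by
$$S_n=(1+T)^{a_n}\gamma_n-1,\qquad a_n=p^{-n}(\exp(p^n)-1).$$

For an endpoint $s$ of $I$, let $|\cdot|_s$ be the Gauss norm defined by $e$. Since $\gamma_ne\to e$, $|\gamma_n(T)/T-1|_s\to0$ and $a_n\to1$, the operator $S_n$ tends to $T$ in operator norm. Multiplication by $T$ scales the norm, so
$$|S_n^k-T^k|_s\le\epsilon_n|T|_s^k\quad\text{for all }k\in\mathbb Z,\qquad\text{with }\epsilon_n\to0.$$
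Hence $J_n:\sum f_i(T)e_i\mapsto\sum f_i(S_n)e_i$ is well defined and satisfies $|J_n-1|_s\le\epsilon_n$. It is therefore bijective for large $n$, which gives the first assertion. The second follows from $M_n=J_n^{-1}(M)$. ∎

Take $I=[s/p,s]$. Consecutive annuli $\mathcal A_n^I$ meet in a circle, and the modules of the lemma glue to a vector bundle $\mathcal N$ on $X\times\{v(y)\le r'\}$ for some $r'$. Since $\psi$ enlarges the annulus of convergence, all elements of $D^{\psi=1}$ converge on one fixed annulus. For small $r'$, the operator $1-\varphi$ thus defines a map $\mathcal H\to\mathcal N$. We choose $r'$ to work for $D^*$ as well.

**Lemma 2.2.2.** *The map $\mathcal H\to\mathcal N$ is an isomorphism over $v(y)<r'$.*

*Proof.* The ranks agree, so it suffices to prove injectivity on fibres. We may take $A=E$ and fix $\kappa$. Since $H^0$ and $H^2$ vanish, all classes in $H^1(D\otimes\kappa^{-1})$ and $H^1(D^*\otimes\kappa)$ come from $\Delta$-invariant elements $a\in D^{\psi=1}$ and $b\in(D^*)^{\psi=1}$.

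Let $\{\,,\}$ be the residue pairing. It is $\Gamma$-invariant, and $\varphi$ and $\psi$ are adjoint for it. By the cup product formula in the Herr complex, the Tate pairing of the two classes is a nonzero multiple of
$$\{w,(1-\varphi)b\},\qquad w=(\gamma-\kappa(\gamma))^{-1}(1-\varphi)a,$$
where $w$ is defined near the boundary.

Suppose that the section $(1-\varphi)a$ of $\mathcal N$ vanishes at $\kappa$. Then $w$ extends to $v(y)\le r'$, and the residue may be computed on the circle corresponding to $v(y)=r'$. There $(\gamma-\kappa(\gamma))^{-1}$ is a limit of polynomials in $\gamma$. But adjointness gives $\{(1-\varphi)\gamma^ia,(1-\varphi)b\}=0$ for all $i$. So the class of $a$ vanishes by Tate duality. ∎

**2.2.3.** *The approximations.* Work locally on $X$. Choose a basis $e$ of $D^I$ and a generator $\omega$ of $\ell(D)$, and write $\wedge e=a(T)\omega$. For $n\gg0$ the lemmas identify $\mathcal L$ with $\det\mathcal N$ over $X\times\mathcal A_n^I$. Define a trivialization there by
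$$\beta_n^e(\wedge e^{(n)})=\lambda^na(Y_n).$$
Let $z$ generate $\mathcal L$ over a closed disc containing $\mathcal A_n^I$, and put
$$\xi_n:\mathcal L|_{y=0}\xrightarrow{\ \sim\ }\ell(D),\qquad z(0)\mapsto c(\beta^e_n(z))\,\omega.$$
Such $z$ exist locally on $X$ by 2.1.4. The map does not depend on $z$, by 2.1.3, or on $\omega$.

**Theorem 2.2.4.** *The $\xi_n$ converge to an isomorphism $\xi_D:\mathcal L|_{y=0}\to\ell(D)$ which is independent of $I$ and $e$. It commutes with base change and is multiplicative in direct sums.*

*Proof.* For two bases, Lemma 2.2.1 gives
$$\beta_n^{e'}/\beta_n^e=\det M(Y_n)/\det M_n(Y_n)\longrightarrow1$$
uniformly. Thus changing $e$ changes $\xi_n$ by a factor tending to $1$. The same holds for changing $I$, since two intervals lie in a third and $c$ is unchanged by shrinking.

Now take $I=[s/p,s]$. Then $\varphi(e)$ is a basis on the circle $v(T)=s/p$. We have $e^{(n+1)}=(\varphi e)^{(n)}$ and $\varphi(a)(Y_n)=a(Y_{n+1})$. Therefore $\beta_{n+1}^e=\beta_n^{\varphi e}$ on $\mathcal A_n^I\cap\mathcal A_{n+1}^I$. It follows that $\xi_{n+1}/\xi_n\to1$, so the sequence converges. The last two properties hold for each $\xi_n$. ∎

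In particular $\xi_D$ is defined over any reduced rigid space. If the fibres of $D$ have $H^0=H^2=0$, it is an isomorphism $\det H^1(D)\to\ell(D)$.

## 3. On Gauss sums

### 3.1. The de Rham volume form and change of weights

**3.1.1.** *The ratio $\Theta$.* Call a de Rham module $D$ over $\mathcal R_E$ *generic* if neither $1$ nor $p^{-1}$ is an eigenvalue of $\varphi$ on $D_{\rm cris}(D)$. Then $H^0(D)=H^2(D)=0$, and there is an exact sequence
$$0\to D_{\rm dR}(D)/\mathrm{Fil}^0\xrightarrow{\exp}H^1(D)\xrightarrow{\exp^*}\mathrm{Fil}^0D_{\rm dR}(D)\to0.$$
Both maps are functorial and are defined in de Rham families [Na, §2]. The sequence identifies $\det H^1(D)$ with $\det D_{\rm dR}(D)$.

If $\det D$ has weight $w$, the latter line is $(\mathbb Q_p(\mu_{p^\infty})\otimes t^{-w}\ell(D))^\Gamma$. Dropping $t^{-w}$ and multiplying the scalars in $\mathbb C_p$, we get a nonzero map
$$d_D:\det H^1(D)\to\ell(D)\otimes_E\mathbb C_p.$$
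Put
$$\Theta(D)=d_D/\xi_D\in\mathbb C_p^\times.$$
This ratio is multiplicative in direct sums, and $\Theta(D\otimes\mathrm{unr}(\alpha))$ is analytic in $\alpha$ on the locus where the twist is generic.

Suppose that $D=D(V)$ for a Galois representation $V$, or for a family of them. Then $\ell(D)=(\widehat{\mathbb Q_p^{\rm ur}}\,\widehat\otimes\det V)^{\ker\varepsilon}$, which gives an analytic map
$$\mathrm{per}:\ell(D)\to\det V\,\widehat\otimes_E\,\mathbb C_p.$$
For de Rham $V$, the resulting map $\det D_{\rm dR}(V)\to\det V\otimes_E\mathbb C_p$ is the determinant of the Hodge–Tate comparison isomorphism.

**3.1.2.** *Induced modules.* Let $K\subset\overline{\mathbb Q}_p$ be finite over $\mathbb Q_p$, with uniformizer $\pi$ and residue field of order $q$. Assume that $E$ contains its Galois closure, and let $x:K^\times\to E^\times$ be the inclusion. Call a smooth character $\vartheta$ of $K^\times$ *generic* if $\vartheta\ne1,\mathrm{unr}(q)$. For such $\vartheta$ and $k\ge0$ put
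$$D_k(\vartheta)=\mathrm{Ind}_K^{\mathbb Q_p}\,\mathcal R_K(\vartheta x^{-k}\varepsilon).$$
This is a generic de Rham module. It has weight $1-k$ at the inclusion of $K$ in $E$, and weight $1$ at the other embeddings.

**Proposition 3.1.3.** *For $k\ge1$ one has*
$$\Theta(D_k(\vartheta))=\pm\frac{\Theta(D_0(\vartheta))}{(k-1)!},$$
*with a sign independent of $k$ and $\vartheta$.*

*Proof.* Let $k\ge0$, $D'=D_k(\vartheta)$ and $D=D_{k+1}(\vartheta)$. There is an inclusion $\iota:D'\to D$ with $\det D'=t\det D$; see [KPX, §6.2]. We identify $\ell(D')=t\,\ell(D)$ with $\ell(D)$.

The quotient $Q=D/D'$ is supported at the points $T=\zeta_{p^m}-1$. Its fibres $Q_m$ have rank one over $\mathbb Q_p(\zeta_{p^m})\otimes E$ and weight $-k$. The operator $\psi$ acts through the normalized traces $Q_{m+1}\to Q_m$. So $\psi-1$ is surjective on $Q$, with kernel $\varprojlim Q_m$. For large $m$, the representation $Q_m\otimes_E\overline{\mathbb Q}_p$ is induced from $\varepsilon^{-k}|_{\Gamma_m}$.

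The cone of $\mathcal C'\to\mathcal C$ is therefore a torsion sheaf in degree $1$, supported on the zeros of $\mathrm{wt}+k$ and of length one at each. Thus $\iota/(\mathrm{wt}+k)$ is an isomorphism $\mathcal L'\to\mathcal L$. Let $j$ be its fibre at $y=0$.

Compute both volume forms with one basis $e$, on a circle where $t$ has no zeros. Passing from $D$ to $D'$ replaces $\lambda$ by $p\lambda$ and $a$ by $a/t$. Hence $\beta_n\circ\iota=\mathrm{wt}\cdot\beta_n'$. On the corresponding circles of $\mathcal W$ we have $|\mathrm{wt}|\to\infty$, so $\mathrm{wt}/(\mathrm{wt}+k)\to1$. This proves that
$$\xi_D\circ j=\xi_{D'}.$$

If $k\ge1$, then $D$ and $D'$ have the same $D_{\rm dR}$ and the same $\mathrm{Fil}^0$. By functoriality $d_D\circ j=k^{-1}d_{D'}$.

If $k=0$, the map $H^1(D')\to H^1(D)$ still commutes with $\exp$. Its kernel is $H^0(Q)=\mathrm{Fil}^0D_{\rm dR}(D)$, embedded by $\exp$, and its cokernel is $H^1(Q)$. The derivative of $\iota$ with respect to $\mathrm{wt}$ induces a map from this kernel to this cokernel. It is the Bockstein map for the deformation $\kappa^{-1}=1-\mathrm{wt}\cdot\log\varepsilon$, hence cup product with $\log\varepsilon$ up to a universal sign. But $\exp^*$ is the inverse of this cup product ([Ka, II, §1], [Na, §2]). So $d_D\circ j=\pm d_{D'}$. ∎

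### 3.2. Characters of $K^\times$

Let $\Psi$ be the character of $\mathbb Q_p/\mathbb Z_p$ with $\Psi(p^{-n})=\zeta_{p^n}$, and put $\Psi_K=\Psi\circ\mathrm{Tr}_{K/\mathbb Q_p}$. Let $\mathfrak d$ generate the inverse different of $K$. For a generic $\vartheta$ of conductor $m$ put
$$g_K(\vartheta)=\begin{cases}\displaystyle\sum_{a\in(\mathcal O_K/\pi^m)^\times}\vartheta(a\mathfrak d\pi^{-m})\,\Psi_K(a\mathfrak d\pi^{-m})&\text{if }m\ge1,\\[3ex] \displaystyle\vartheta(\mathfrak d)\,\frac{1-\vartheta(\pi)^{-1}}{1-q^{-1}\vartheta(\pi)}&\text{if }m=0.\end{cases}$$
This does not depend on $\mathfrak d$ or $\pi$.

**Theorem 3.2.1.** *The quotient $\rho(\vartheta)=\Theta(D_0(\vartheta))/g_K(\vartheta)$ is a constant $\nu_K$, independent of the generic character $\vartheta$.*

The proof occupies the next four paragraphs.

**3.2.2.** *Connected components of the character variety.* Let $\mathfrak X$ be the smooth curve of locally $K$-analytic characters $\delta$ of $\mathcal O_K^\times$. We regard them as Galois characters by setting $\delta(\pi)=1$. The Lubin–Tate character $\chi_\pi$ is the point $a\mapsto a$.

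Write $\mathcal O_K^\times=\mu(K)\times\Lambda$. The logarithm embeds $\Lambda$ with finite index in an $\mathcal O_K$-lattice of $K$. The character variety of that lattice is a disc over $\mathbb C_p$ by [ST, §3], and it surjects onto that of $\Lambda$. So the connected components of $\mathfrak X_{\mathbb C_p}$ are indexed by the characters of $\mu(K)$.

The powers of $\chi_\pi$ accumulate in each component. Hence $\{\chi_\pi^k:k\ge k_0\}$ is Zariski dense for every $k_0$. This remains true after removing finitely many points from $\mathfrak X$.

**3.2.3.** *Input from Lubin–Tate theory.* Let $\mathcal F$ be a Lubin–Tate group for $\pi$, with invariant derivation $\partial=d/d\log_{\mathcal F}$. Let $\eta=(\eta_m)$ generate its Tate module, let $t_\pi\in B_{\rm dR}^+$ be its period, and put $K_m=K(\eta_m)$.

Choose an $\mathcal O_K$-generator $t'(Z)=\exp(\Omega\log_{\mathcal F}Z)$ of $\mathrm{Hom}_{\mathcal O_{\mathbb C_p}}(\mathcal F,\widehat{\mathbb G}_m)$. Define $\mathfrak d$ by requiring that $t'$ map $a\eta$ to $\mathrm{Tr}(\mathfrak da)\zeta$. Then $t'([a]\eta_m)=\Psi_K(a\mathfrak d\pi^{-m})$. We need three facts.

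(a) *Fourier theory* [ST]. The transform $\mu\mapsto\mu(a\mapsto t'([a]Z))$ identifies the locally $K$-analytic $\mathbb C_p$-valued distributions on $\mathcal O_K$ with the functions on the open unit disc. The operator $\partial$ corresponds to multiplication by $\Omega x$.

(b) *The period relation.* One has $\Omega\,t_\pi\equiv\mathfrak d\,t$ modulo $\mathrm{Fil}^2B_{\rm dR}$. This is the compatibility of the Hodge–Tate decomposition with Cartier duality [Fo, §5]. Indeed, the pairing of $a\eta$ with $t'$ is $\sum_\sigma\sigma(\mathfrak da)$, and the term coming from $\mathrm{Lie}(\mathcal F)$ is $a\,\Omega t_\pi/t$.

(c) *Kato's explicit reciprocity law* ([Ka, II, 2.1.7]; see also [SV]). Let $u$ be a norm-compatible system of principal units of the $K_m$, with Coleman series $f_u$. For $k,m\ge1$, the image under $\exp^*$ of its class in $H^1(K_m,\chi_\pi^{-k}(1))$ is
$$\pm\frac{\pi^{-mk}}{(k-1)!}\,(\partial^k\log f_u)(\eta_m)\cdot t_\pi^kt^{-1}\otimes\eta^{-k}\otimes\zeta,$$
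with an overall sign fixed by conventions.

Let $\mu_u$ be the restriction to $\mathcal O_K^\times$ of the distribution attached to $\log f_u$ by (a). Then $\delta\mapsto\mu_u(\delta)$ is analytic on $\mathfrak X_{\mathbb C_p}$. The system $u$ also defines an analytic family of classes $u_\delta\in H^1(K,\delta^{-1}(1))$.

Let $\theta\in\mathfrak X$ have finite order and let $k\ge1$. Put
$$\delta=\theta\chi_\pi^k,\qquad\vartheta=\delta^{-1}x^k=\theta^{-1}\mathrm{unr}(\pi^k),$$
and assume that $\vartheta$ is generic. We claim that the Hodge–Tate period of $\exp^*(u_\delta)$ is
$$\pm\frac{g_K(\vartheta)}{(k-1)!}\,\delta(\mathfrak d)\,\mu_u(\delta).\tag{1}$$

If $\theta$ has conductor $m\ge1$, we corestrict (c) from $K_m$. By (a),
$$\sum_a\theta(a)^{-1}(\partial^k\log f_u)([a]\eta_m)=\Omega^k\mu_u(\delta)\sum_a\theta(a)^{-1}\Psi_K(a\mathfrak d\pi^{-m}).$$
Now (1) follows from (b) and the identities $\vartheta(\pi)=\pi^k$ and $\vartheta(\mathfrak d)\delta(\mathfrak d)=\mathfrak d^k$.

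If $\theta=1$, put $b=(\partial^k\log f_u)(0)$. The norm relation for $f_u$ shows that the sum of $\partial^k\log f_u$ over $\mathcal F[\pi]$ is $\pi^kb$. So corestriction from $K_1$ gives the coefficient $(1-\pi^{-k})b/(k-1)!$, while $\Omega^k\mu_u(\delta)=(1-q^{-1}\pi^k)b$. This again gives (1).

For each such $\delta$ there is a $u$ with $\mu_u(\delta)\ne0$. Indeed, along the Lubin–Tate tower, both $H^2_{\rm Iw}(\mathbb Z_p(1))$ and the quotient of $H^1_{\rm Iw}(\mathbb Z_p(1))$ by the units carry the trivial action. Since $\delta\ne1$, descent shows that the $u_\delta$ span $H^1(K,\delta^{-1}(1))$. On this space $\exp^*$ is nonzero.

**3.2.4.** *Interpolating the quotient.* Let $V_\delta=\mathrm{Ind}_K^{\mathbb Q_p}\delta^{-1}(1)$, a family over $\mathfrak X$. Fix coset representatives for $G_K$ in $G_{\mathbb Q_p}$, the first being $1$. They give a basis $\mathbf v$ of $V_\delta$, indexed by the embeddings $\sigma:K\to E$. At de Rham points, the comparison isomorphism is diagonal with respect to this basis and the decomposition of $D_{\rm dR}$ by embeddings.

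For $\sigma\ne\mathrm{id}$, the weight of $\delta$ at $\sigma$ vanishes identically on $\mathfrak X$. By Sen theory in families [Se],
$$\big(\mathbb C_p\widehat\otimes_{K,\sigma}\mathcal O_{\mathfrak X}(\delta^{-1})\big)^{G_K}$$
is a line bundle which generates the ambient module and commutes with specialization. Over $\mathfrak X_{\mathbb C_p}$ it has a unique generator $s_\sigma$ of period $1$.

The exact sequence of Banach representations
$$0\to\mathbb Q_p(1)\to(B_{\rm cris}^+)^{\varphi=p}\to\mathbb C_p\to0$$
turns $s_\sigma$ into an analytic family of classes $\exp(s_\sigma)\in H^1(V_\delta)$. At the points $\theta\chi_\pi^k$ these are Bloch–Kato exponentials. Define
$$\Phi_u(\delta)=\mathrm{per}\,\xi\Big(u_\delta\wedge\bigwedge_{\sigma\ne\rm id}\exp(s_\sigma)\Big)\Big/\wedge\mathbf v.$$
By Theorem 2.2.4, this function is analytic on $\mathfrak X_{\mathbb C_p}$ away from $\delta=1,\varepsilon$.

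At $\delta=\theta\chi_\pi^k$ we have $D(V_\delta)=D_k(\vartheta)$. The expression defining $\Phi_u(\delta)$, with $d$ in place of $\xi$, equals (1). The factorial cancels against the one in Proposition 3.1.3, and we obtain
$$\rho\big(\theta^{-1}\mathrm{unr}(\pi^k)\big)\,\Phi_u(\delta)=\pm\,\delta(\mathfrak d)\,\mu_u(\delta),\tag{2}$$
with a fixed sign.

**3.2.5.** *Approximation by large weights.* Fix $\theta$. The function $\rho_\theta(\alpha)=\rho(\theta^{-1}\mathrm{unr}(\alpha))$ is analytic and nowhere zero on $\mathbb G_m\setminus\{1,q\}$. Here we use that $\xi$ is defined outside the étale locus. On a small punctured disc we can therefore write
$$\rho_\theta(\alpha)=\alpha^jH(\alpha),$$
with $j\in\mathbb Z$ and $H$ a unit on the whole disc.

Fix a large $k$, and choose $u$ with $\mu_u(\theta\chi_\pi^k)\ne0$. Put $k_i=k+(q-1)p^i$. Then
$$\theta\chi_\pi^{k_i}\to\theta\chi_\pi^k\quad\text{in }\mathfrak X,\qquad\text{whereas}\qquad\pi^{k_i}\to0.$$
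By (2), $\rho_\theta(\pi^{k_i})$ tends to the nonzero number $\rho_\theta(\pi^k)$. This forces $j=0$ and $\rho_\theta(\pi^k)=H(0)$. Since this holds for all large $k$, the function $\rho_\theta$ is a constant $\nu_\theta$.

Equation (2) now says that
$$\nu_1\Phi_u(\delta)=\pm\,\delta(\mathfrak d)\,\mu_u(\delta)$$
for all $u$ and all $\delta=\chi_\pi^k$ with $k$ large. By 3.2.2 this identity holds wherever $\Phi_u$ is defined. Evaluate it at $\theta\chi_\pi^k$, with $\mu_u(\theta\chi_\pi^k)\neq0$, and compare with (2). We get $\nu_\theta=\nu_1$. This proves Theorem 3.2.1. ∎

### 3.3. Artin representations

For an Artin character $\chi$ of $G_{\mathbb Q_p}$, let $V_\chi$ be the *dual* of a representation with character $\chi$. Let $\tau(\chi)$ be the Galois Gauss sum [Fr], viewed in $\overline{\mathbb Q}_p$ through an embedding which carries the standard additive character to $\Psi$. If $\chi$ does not contain the trivial character, put
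$$g(\chi)=\tau(\chi)\,\frac{\det(1-\mathrm{Fr}^{-1}\mid\chi^{\mathcal I})}{\det(1-p^{-1}\mathrm{Fr}\mid\chi^{\mathcal I})},$$
where $\mathcal I$ is inertia and $\mathrm{Fr}$ is arithmetic Frobenius.

Galois Gauss sums are multiplicative in direct sums and inductive in degree zero, and the Euler factors are inductive. For a character of $G_K$ of degree one, the corresponding expression is $g_K(\chi^{-1})$. The inverse appears because the classical reciprocity map is inverse to ours.

**Corollary 3.3.1.** *Put $\nu=\nu_{\mathbb Q_p}$. For every irreducible Artin character $\chi\ne1$,*
$$\Theta\big(D(V_\chi(1))\big)=\nu^{\chi(1)}g(\chi).$$

*Proof.* For unramified $\chi$ this is Theorem 3.2.1. Suppose that $\chi$ is ramified and factors through a finite group $G$. Brauer's theorem in degree zero gives
$$\chi=\chi(1)\cdot1+\sum_i n_i\,\mathrm{Ind}_{K_i}^{\mathbb Q_p}(\theta_i-1),$$
with characters $\theta_i$ of degree one of subgroups of $G$.

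Twist this relation by the unramified character $\mathrm{Fr}\mapsto\alpha$, where $\alpha\ne1$ is a root of unity of order prime to $|G|$. All the characters of degree one become generic. Theorem 3.2.1 applies and the constants $\nu_{K_i}$ cancel. So the formula holds for these twists of $\chi$.

Since $\chi^{\mathcal I}=0$, both sides of the twisted formula are analytic in $\alpha\in\mathbb G_m$, the right side being a monomial. They agree at infinitely many points of the affinoid $|\alpha|=1$, hence at $\alpha=1$. ∎

## 4. On integrality

### 4.1. Determinants over group rings

Let $G$ be a finite group. For an invertible matrix $h$ over a group ring of $G$, let $\mathrm{Det}(h)$ be the function sending a character to the determinant of $h$ in the corresponding representation. Let $\mathbf A$ be the $p$-adic completion of $\mathbb Z_p[[T]][T^{-1}]$, and write $\mathbf A(y)$ for the same ring in the variable $y$.

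A unit of $\mathbf A(y)\otimes\mathcal O_E$ factors uniquely as $c\,y^jh^+h^-$, where $h^+\in\mathcal O_E[[y]]^\times$ and $h^-\in\mathcal O_E\langle y^{-1}\rangle^\times$ have constant term $1$. If it is also a unit on an annulus $0<v(y)\le s$, then $c$ is the constant term of 2.1.3. Indeed, the factorizations on all closed subannuli then coincide, and their factors lie in these two rings.

**Lemma 4.1.1.** *Let $W$ be the ring of integers of a finite unramified extension of $\mathbb Q_p$, and let $h\in\mathrm{GL}_r((\mathbf A(y)\otimes W)[G])$. Then $\chi\mapsto c(\mathrm{Det}(h)(\chi))$ belongs to $\mathrm{Det}(W[G]^\times)$.*

*Proof.* Let $J$ be the radical of $W[G]$. Modulo $J$, the ring is a product of matrix rings over fields of Laurent series. By the Cartan decomposition and lifting of idempotents,
$$h=a\Big(\sum_i\epsilon_iy^{m_i}\Big)b\,h_1.$$
Here $a,b\in\mathrm{GL}_r(W[G][[y]])$, the $\epsilon_i$ are orthogonal idempotents of $\mathrm M_r(W[G])$ with sum $1$, and $h_1\equiv1\bmod J$.

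Successive approximation modulo the powers of $J$ gives $h_1=h_+h_-$, with $h_+$ invertible over $W[G][[y]]$, with $h_-$ invertible over $W[G]\langle y^{-1}\rangle$, and with $h_-(\infty)=1$. The function in question is therefore $\mathrm{Det}(a(0)b(0)h_+(0))$. As $W[G]$ is semilocal, this is the determinant of a unit. ∎

We also use the fixed point theorem of Chinburg, Pappas and Taylor, in the following special case.

**Theorem 4.1.2** ([CPT, Thm. 1.1]). *Let $R'/R$ be a finite Galois extension of complete discrete valuation rings, both with uniformizer $p$ and a lift of Frobenius. Then*
$$\mathrm{Det}(\mathrm{GL}(R'[G]))^{\mathrm{Gal}(R'/R)}=\mathrm{Det}(\mathrm{GL}(R[G])),$$
*where the Galois group acts on the coefficients.*

### 4.2. The volume form on a regular representation

Let $L/\mathbb Q_p$ be Galois with group $G$. Put $\mathbb T=\mathrm{Ind}_L^{\mathbb Q_p}\mathbb Z_p(1)$, a free $\mathbb Z_p[G]$-module with a standard generator. For a $G$-module $P$ put $P_\chi=(P\otimes V_\chi)^G$, so that $\mathbb T_\chi=V_\chi(1)$. Fix a basis $\mathbf v$ of each $V_\chi$. A basis of $P$ over a group ring then induces a basis of $P_\chi$.

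**Theorem 4.2.1.** *There are a bounded complex $P_0^\bullet$ of finite free based $\mathbb Z_p[G]$-modules representing $R\Gamma(L,\mathbb Z_p(1))$, and a ring $W$ as in Lemma 4.1.1, with the following property. If $z_\chi$ is the induced basis of $(\det R\Gamma(\mathbb Q_p,V_\chi(1)))^{-1}$, then*
$$\big(\chi\mapsto\mathrm{per}\,\xi(z_\chi)/\wedge\mathbf v\big)\in\mathrm{Det}(W[G]^\times).$$

We prove this for the approximations $\xi_n$, treating each factor in their definition separately.

**4.2.2.** *An integral basis.* Let $\mathbb D$ be the étale $(\varphi,\Gamma)$-module of $\mathbb T$ over $\mathbf A$. Up to a twist it is a $G$-Galois algebra over $\mathbf A$. By the normal basis theorem it is free of rank one over $\mathbf A[G]$. Being a generator is a condition modulo $p$, so we may choose an overconvergent generator $e$.

For small rational $s$, let $\mathbf A^s\subset\mathbf A$ be the subring of series which converge on $0<v(T)\le s$. It is complete for $|\cdot|_s$, and its $p$-adic completion is $\mathbf A$. The overconvergent module is $\mathbb D^s=\mathbf A^s[G]e$.

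The proof of Lemma 2.2.1 applies to the norm $|\cdot|_s$ on $\mathbb D^s$. For $n\gg0$ it shows that $(\mathbb D^{s/p^n})^{\psi=0}$ is free on $e^{(n)}$ over $\mathbf B_n[G]$, where
$$\mathbf B_n=\mathbf A^s(Y_n)\otimes_{\mathbb Z_p[[\Gamma_n]]}\mathbb Z_p[[\Gamma]].$$
This has two consequences.

- After $p$-adic completion, $\mathbb D^{\psi=0}$ is free on $e^{(n)}$ over $\mathbf B[G]$, where $\mathbf B=\mathbf A(y)[\Delta]$.
- The elements $e_\chi^{(n)}$ form a basis of the bundle $\mathcal N$ for $V_\chi(1)$ on the entire annulus $0<v(Y_n)\le s$. Indeed, on each closed subannulus their span is dense and closed, and their number is the rank.

**4.2.3.** *The Iwasawa complex.* The complex $R\Gamma_{\rm Iw}(\mathbb T)$ is perfect over $\mathbb Z_p[G][[\Gamma]]$. Its $H^1$ is $\mathbb D^{\psi=1}$, which is overconvergent, and its $H^2$ is finite over $\mathbb Z_p$ [CC]. We claim that
$$1-\varphi:\mathbf B\otimes_{\mathbb Z_p[[\Gamma]]}\mathbb D^{\psi=1}\longrightarrow\mathbb D^{\psi=0}$$
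is an isomorphism; compare [Co, §VI.1].

By the Euler characteristic formula, both sides are free of the same rank over the discrete valuation ring $\mathbf A(y)$. So it suffices to check surjectivity modulo $p$. There $\sum_i\varphi^i(Y_n^me^{(n)})$ converges for large $m$, and it is a preimage of $Y_n^me^{(n)}$ in $(\mathbb D/p)^{\psi=1}$. The image of $\mathbb D^{\psi=1}$ in this module has finite index. The claim follows.

Thus $\mathbf B\otimes R\Gamma_{\rm Iw}(\mathbb T)$ is quasi-isomorphic to the based free module $\mathbf B[G]e^{(n)}$ in degree $1$. The map $K_0(\mathbb Z_p[G][[\Gamma]])\to K_0(\mathbf B[G])$ is injective, as one sees modulo radicals. We may therefore represent $R\Gamma_{\rm Iw}(\mathbb T)$ by a bounded complex $P^\bullet$ of finite free based modules. Let $P_0^\bullet$ be its $\Gamma$-coinvariants. The bases give generators $\tilde z_\chi$ of $\mathcal L$ over $\mathcal W$, with $\tilde z_\chi(0)=z_\chi$.

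The torsion of the above quasi-isomorphism lies in $K_1(\mathbf B[G])$. Let $h$ be a matrix representing its image in $K_1(\mathbf A(y)[G])$. Then
$$\tilde z_\chi\big/\wedge e_\chi^{(n)}=\mathrm{Det}(h)(\chi).$$
The map $1-\varphi$ is already defined over $\mathbf B_n$. So this Laurent series is also the ratio of the two sections of $\mathcal L$ on $0<v(Y_n)\le s$. For large $n$ it is a unit on that annulus, by Lemma 2.2.2 and 4.2.2. Hence its two constant terms agree. By Lemma 4.1.1 they define an element of $\mathrm{Det}(\mathbb Z_p[G]^\times)$.

**4.2.4.** *The determinant line.* Let $\mathbf A_L$ be the unramified extension of $\mathbf A$ attached to $L(\mu_{p^\infty})$. Let $W$ be the ring of Witt vectors of the residue field of $L(\mu_{p^\infty})$.

Over $\mathbf A_L$, the element $e$ differs from the standard generator of $\mathbb T$ by some $b\in\mathbf A_L[G]^\times$. Thus
$$\wedge e_\chi=\mathrm{Det}(b)(\chi)\cdot\wedge\mathbf v.$$
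Every $\det V_\chi$ becomes trivial over $\mathbb Q_p^{\rm ab}=\mathbb Q_p^{\rm ur}(\mu_{p^\infty})$. So $\mathrm{Det}(b)$ is fixed by $\mathrm{Gal}(\mathbf A_L/\mathbf A\otimes W)$. By Theorem 4.1.2, it equals $\mathrm{Det}(b')$ for an invertible matrix $b'$ over $(\mathbf A\otimes W)[G]$.

Write $\wedge e_\chi=a_\chi\omega_\chi$ as in 2.2.3. For small $s$, the function $a_\chi$ is a unit on $0<v(T)\le s$. By 2.1.3,
$$c(a_\chi(Y_n))\,\mathrm{per}(\omega_\chi)=c(\mathrm{Det}(b')(\chi))\cdot\wedge\mathbf v.$$

**4.2.5.** *Proof of Theorem 4.2.1.* Combining the preceding formulas gives
$$\mathrm{per}\,\xi_n(z_\chi)/\wedge\mathbf v=\lambda_\chi^n\cdot c(\mathrm{Det}(h)(\chi))\cdot c(\mathrm{Det}(b')(\chi)).$$
Here $\lambda_\chi$ is the value of $\det V_\chi$ at $p\in\mathbb Q_p^\times$, so $\chi\mapsto\lambda_\chi$ is the determinant of an element of $G$. The other two factors lie in $\mathrm{Det}(W[G]^\times)$ by Lemma 4.1.1. This group is compact, so it contains the limit as $n\to\infty$. ∎

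## 5. Comparing epsilon constants and Euler characteristics

**5.1.1.** *Breuning's invariant.* By definition [Br, §§2–3],
$$R_{L/K}=T_{L/K}+C_{L/K}+U_{L/K}-M_{L/K}.$$
Each term lies in
$$K_0(\mathbb Z_p[G],\overline{\mathbb Q}_p)=\mathrm{Hom}(R_G,\overline{\mathbb Q}_p^\times)/\mathrm{Det}(\mathbb Z_p[G]^\times),$$
where $R_G$ is the group of virtual characters. For $K=\mathbb Q_p$ the terms are as follows.

- $T_{L/\mathbb Q_p}$ is the class of the Galois Gauss sum, and $M_{L/\mathbb Q_p}$ is a quotient of Euler factors. Their difference is represented by a function whose value at an irreducible $\chi\ne1$ is $g(\chi)$.
- Let $\Lambda=\mathbb Z_p[G]a$ be a sufficiently small lattice in $L$. The fundamental class defines a perfect $2$-extension of $\mathbb Z$ by $L^\times/\exp\Lambda$, which the valuation trivializes rationally. The term $C_{L/\mathbb Q_p}$ is the $p$-part of its refined Euler characteristic, minus the class of the resolvent $\mathrm{Det}(\sum_\sigma\sigma(a)\sigma^{-1})$. This difference is independent of $\Lambda$.
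- The unramified term $U_{L/\mathbb Q_p}$ is represented by an element of $\mathrm{Det}(\mathcal O^t[G]^\times)$, where $\mathcal O^t$ is the ring of integers of the maximal tame extension of $\mathbb Q_p$.

We use three results of [Br, §3].

(i) The elements $R_{L/K}$ are compatible with passage to subgroups and to quotients of $G$.

(ii) One has $R_{L/K}\in K_0(\mathbb Z_p[G],\mathbb Q_p)$. Hence, by Taylor's fixed point theorem, $R_{L/K}$ vanishes if and only if it is trivial modulo $\mathrm{Det}(\mathcal O^t[G]^\times)$.

(iii) $R_{L/K}=0$ if $L/K$ is tame. We need only the unramified case.

**Theorem 5.1.2.** *One has $R_{L/K}=0$ for every finite Galois extension $L/K$ of $p$-adic fields.*

*Proof.* By (i) we may assume that $K=\mathbb Q_p$. We first express $C_{L/\mathbb Q_p}$ through the complex $P_0^\bullet$ of Theorem 4.2.1.

This complex has $H^1=\widehat{L^\times}$, the $p$-adic completion, and $H^2=\mathbb Z_p$. Since it is perfect, its extension class generates $H^2(G,\widehat{L^\times})$. After rescaling $H^2$ by a unit, it is the class used in 5.1.1. The rescaling affects only the trivial character. So the cone of $(\exp\Lambda)[-1]\to P_0^\bullet$ represents the completed $2$-extension of 5.1.1.

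Let $\chi\ne1$ be irreducible. The $\chi$-part of the cone is acyclic. The value of its Euler characteristic is the ratio $z'_\chi/z_\chi$, where $z'_\chi$ is the basis of $\det H^1(V_\chi(1))$ induced by $\exp(a)$. The Bloch–Kato exponential for $\mathbb Q_p(1)$ is the usual exponential, so the value of the resolvent is $\mathrm{per}\,d(z'_\chi)/\wedge\mathbf v$.

Thus $C_{L/\mathbb Q_p}$ has a representative whose value at each such $\chi$ is the inverse of
$$\mathrm{per}\,d(z_\chi)/\wedge\mathbf v=\Theta\big(D(V_\chi(1))\big)\cdot\mathrm{per}\,\xi(z_\chi)/\wedge\mathbf v.$$
Conventions on the ordering of bases can alter this only by $(\pm1)^{\chi(1)}=\mathrm{Det}(\pm1)(\chi)$. By Corollary 3.3.1 and Theorem 4.2.1, $R_{L/\mathbb Q_p}$ is therefore represented modulo $\mathrm{Det}(\mathcal O^t[G]^\times)$ by a function $f_L$ with
$$f_L(\chi)=\nu^{-\chi(1)}\quad\text{for all irreducible }\chi\ne1.$$

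It remains to deal with $\nu$ and with the trivial character. Let $L'$ be the compositum of $L$ with the unramified extension of $\mathbb Q_p$ of degree $p|G|$. Let $Z$ be the Galois group of that unramified extension, and put
$$b=\frac{f_{L'}(1)-\nu^{-1}}{p|G|}.$$
The restriction of $f_{L'}$ to the characters of $Z$ is the determinant of $\nu^{-1}+b\sum_{z\in Z}z$. Since $Z$ is abelian, (i) and (iii) show that this element lies in $\mathcal O^t[Z]^\times$. Its coefficients give $b\in\mathcal O^t$, and its value at a nontrivial character gives $\nu\in(\mathcal O^t)^\times$.

The restriction of $f_{L'}$ to the characters of $G$ is the determinant of
$$\nu^{-1}+pb\sum_{\sigma\in G}\sigma,$$
which is now a unit of $\mathcal O^t[G]$. By (i) and (ii), $R_{L/\mathbb Q_p}=0$. ∎

**Corollary 5.1.3.** *Let $N/F$ be a Galois extension of number fields.*

*(a) The equivariant epsilon constant conjecture [BB, Conj. 4.1] holds for $N/F$.*

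*(b) One has $\Omega(N/F,2)=W_{N/F}$.*

*(c) The conjectures of [BrB] on the equivariant leading terms of Artin $L$-functions at $s=0$ and at $s=1$ are equivalent for $N/F$.*

*Proof.* By [Br, §4], the vanishing of $R_{N_w/F_v}$ at all finite places implies (a). By [BB, Rem. 4.2], (a) implies (b). By [BrB, §5], the two leading term conjectures differ by the element whose vanishing is asserted in (a). This gives (c). ∎
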